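\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\NN}{\mathbb N}
\newcommand{\KK}{\mathbb K}\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\foD}{\mathfrak D}\newcommand{\fod}{\mathfrak d}
\newcommand{\prin}{\mathrm{prin}}
\DeclareMathOperator{\up}{up}\DeclareMathOperator{\midd}{mid}
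\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Theta bases for upper cluster algebras without full rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross, Hacking, Keel and Kontsevich attached to a cluster variety an algebra spanned by polynomial theta functions, and a map $\nu$ from it to the upper cluster algebra. We prove that $\nu$ is an isomorphism in every case in which they showed it to be injective, and in many others. We assume neither full rank, nor finite generation, nor a reddening sequence.

The relevant condition is the absence of a non-negative grading. Under this condition $\nu$ is an isomorphism in the degree of each cluster monomial, for every specialization of the coefficients. It is an isomorphism in all degrees if the algebra is totally coprime. An infinite family of examples shows that the condition cannot be dropped.
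\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\subsection{Statement of the main results}
The dual basis conjecture of \cite{FG} predicts a canonical basis for the algebra $\up(V)$ of regular functions on a cluster variety $V$. The candidates for this basis, the \emph{theta functions}, were constructed by Gross, Hacking, Keel and Kontsevich in \cite{GHKK}. In general they are power series. Those which are Laurent polynomials index a basis of the \emph{middle cluster algebra}, and Theorem 0.3 of \cite{GHKK} provides an algebra map
\[
\nu:\midd(V)\to\up(V).
\]
That theorem says $\nu$ is injective for $V=\cA_{\prin}$ and $\cX$, and for $V=\cA$ under a convexity assumption. Cheung, Magee, Mandel and Muller \cite{CMMM} have since removed the assumption. So the polynomial theta functions form a basis of $\up(V)$ exactly when $\nu$ is surjective. This can fail: Zhou \cite{Z} showed that it does for the $\cA$ variety of the Markov quiver. The cluster variables of that example all have positive degree. Our aim is to prove surjectivity when there is no such grading.

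We work over a field $\Bbbk$ of characteristic zero. A seed has an index set $I$, unfrozen indices $J\subset I$, cluster variables $x_i$, and an exchange matrix $\epsilon=(\epsilon_{ji})_{j\in J,i\in I}$. There are positive rational weights $d_j$ with $d_j\epsilon_{jk}=-d_k\epsilon_{kj}$ for $j,k\in J$. As in \cite{GHKK}, the rows $v_j\in\ZZ^I$ of $\epsilon$ are assumed non-zero, and the frozen variables are invertible. The fibre $\cA_t$ of $\cA_{\prin}\to T_M$ has exchange binomials $1+y_j$, where $y_j=t_jx^{v_j}$. Taking all $t_j=1$ gives $\cA$, whose ring of functions is the usual upper cluster algebra. Put
\[
K=\Big\{\beta\in\RR^J\ \Big|\ \sum_j d_j\beta_jv_j=0\Big\}.
\]
This is the real kernel of the map $p_1^*$ of \cite{GHKK}, and it does not depend on the seed. Each $\beta\in K$ defines a grading, in which $x_j$ has degree $\beta_j$ and the frozen variables have degree zero. All cluster variables are homogeneous.

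\begin{definition}
We call the elements of $K$ \emph{balanced gradings}. A balanced grading is \emph{non-negative} if it gives every cluster variable, in every seed, a degree $\ge0$. The \emph{degree} of $x^u$ is the linear form $\beta\mapsto\beta\cdot u$ on $K$. A \emph{cluster degree} is a degree some positive multiple of which is the degree of a cluster monomial. Finally, following \cite{BFZ}, $\cA_t$ is \emph{totally coprime} if in each seed the binomials $1+y_j$ are pairwise coprime.
\end{definition}

\begin{theorem}\label{main}
Suppose that zero is the only non-negative balanced grading. The following hold for every $t$, and in particular for $\cA$:
\begin{enumerate}
\item $\nu:\midd(\cA_t)\to\up(\cA_t)$ is an isomorphism in every cluster degree.
\item If $\cA_t$ is totally coprime, then $\nu$ is an isomorphism in every degree.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
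The polynomial theta functions form a basis of $\up(V)$ in each of the following cases:
\begin{enumerate}
\item $V=\cA_t$, with $t$ arbitrary, if every degree is a cluster degree.
\item $V=\cA_t$, with $t$ arbitrary, if in some seed the $v_j$ lie in a strictly convex cone.
\item $V=\cA_t$, with $t$ arbitrary, if $\dim K=1$ and there are cluster variables of both positive and negative degree.
\item $V=\cA_{\prin}$, $\cX$, or very general $\cA_t$, with no hypothesis.
\end{enumerate}
\end{corollary}

By (2) and (4), ``injective'' may be replaced by ``bijective'' throughout Theorems 0.3(7) and 7.16(7) of \cite{GHKK}. The case of $\cA_{\prin}$ is Question 7.17 there. Surjectivity in cases (2) and (4) is obtained in \cite{GHKK}, Proposition 0.14, when the cluster complex lies in no half-space. The work of Qin \cite{Q} on bases assumes full rank and a reddening sequence. Under those hypotheses every theta function is a polynomial, which we do not require.

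\begin{example}
Add to the Markov quiver two unfrozen vertices and arrows $1\to4$, $1\to5$. Then $K=\RR(e_4-e_5)$, and (2) applies. This seed is not of full rank and is not coprime. By \cite{Mu} it has no reddening sequence.

For a twice-punctured torus, the tagged arcs have degrees $(\pm2,0)$, $(0,\pm2)$ and $(\pm1,\pm1)$. Here (1) applies, although no seed satisfies (2).
\end{example}

Neither part of Theorem \ref{main} holds without the hypothesis on gradings:

\begin{proposition}\label{sharp}
Consider the oriented cycle with an odd number $N\ge3$ of vertices, each arrow having multiplicity $b\ge2$. Then $\cA$ is totally coprime, and
\[
W=(x_1\cdots x_N)^{b-1}\sum_{i\in\ZZ/N}(x_ix_{i+1})^{-b}
\]
lies in $\up(\cA)$ but not in the image of $\nu$.
\end{proposition}

The case $(N,b)=(3,2)$ is the Markov quiver. In all other cases the degree of $W$ is a cluster degree.

\begin{remark}
The statement one would most like is that $\midd(\cA)=\up(\cA)$ if and only if zero is the only non-negative balanced grading. We fall short of it in two ways. We have not removed coprimality from Theorem \ref{main}(2); this would follow if the cluster degrees were always closed under addition. And for the converse we have only the examples of Proposition \ref{sharp}.
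\end{remark}

\subsection{Towards the main theorem}
When there is a positive relation among the $v_j$, a function $f$ on $\cA_t$ has no leading term for the dominance order, and the usual formal expansion in theta functions is unavailable. We therefore start from an arbitrary vertex $u$ of the Newton polytope $\Newt(f)$, and produce from it a theta function supported in $\Newt(f)$.

\S\ref{blsec} contains the two facts about broken lines that make this possible. Both are adapted from \cite{CMMM}. One is a one-sided form of theta reciprocity, which needs no finiteness assumption. The other uses their observation that minimizing broken lines are taut.

The input for these facts is that $f$ is convex along broken lines, a form of the conjecture in \cite{GHKK}, \S8.2. In \S\ref{discsec} we realize broken lines by non-archimedean discs in a general fibre of $\cA_{\prin}$, and then let the fibre tend to $\cA_t$. The idea of deducing convexity from such discs is due to Keel and Yu \cite{KY}, who treat smooth affine varieties. In that setting Fei \cite{F} describes the relevant curves by polynomial congruences, and Mandel \cite{M2} gives virtual counts for general cluster varieties. We need actual curves on varieties that may be far from affine. Their construction is deferred to Appendix \ref{app}.

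The main difficulty is dealt with in \S\ref{convsec}. In the limit a disc may leave $\cA_t$, and then $f$ may acquire a pole on it. We show that a disc can only escape in the direction of a balanced grading. In case (1) of Theorem \ref{main} this does no harm, and in case (2) it cannot happen. \S\ref{proofsec} completes the proofs.

\section{Broken lines and valuations}\label{blsec}

\subsection{Notation and known results}
We regard $\RR^J$ as a subspace of $\RR^I$ and $\epsilon$ as a map $\RR^I\to\RR^J$, with square part $\epsilon_J$. Put $(n,m)=\sum_jd_jn_jm_j$. Then $(n',\epsilon n)$ is skew-symmetric on $\RR^J$, the image of $\epsilon$ is $K^\perp$, and $\epsilon K=0$. For $u\in\ZZ^I$ set $\bar u=(u_j/d_j)_{j\in J}$, so that $(n,\bar u)=n\cdot u$. A vector is \emph{generic} if its coordinates are linearly independent over $\QQ$. For a subset $X\subset\RR^J$ write
\[
L(X)=\{\beta\in\QQ^J\mid(\beta,X)=0\}.
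\]
If $\ell$ is a line through $q$ with rational direction $m$, then $L(\ell)=L(q)\cap m^\perp$ has codimension at most one in $L(q)$.

Let $B$ be a $J\times J$ integer matrix such that $(n',Bn)$ is skew-symmetric for suitable weights. The principal coefficient scattering diagram with exchange matrix $B^T$ is pulled back from a diagram $\foD(B)$ in $\RR^J$. By \cite{GHKK}, Theorem 1.13, it can be described as follows. Monomials are pairs $(m,n)\in\ZZ^J\times\NN^J$, and we write $Z^n$ when $m$ is understood. Each wall $\fod$ lies in a hyperplane $n_\fod^\perp$ with $n_\fod\in\NN^J$. Crossing it multiplies $(m,n)$ by
\[
(1+Z^{n_\fod})^{l_\fod(m+Bn)},
\]
where $l_\fod$ is an integral linear form, zero on $\fod$ and positive on the side we come from. The initial walls have $n_\fod=e_j$ and $l_\fod(m)=\pm m_j$.

Each segment of a broken line for $m$ has a \emph{class} $n$, initially zero, and has velocity $-(m+Bn)$. On crossing $\fod$ the class changes by
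\begin{equation}\label{bend}
(m,n)\longmapsto\big(m,\ n+\kappa\,l_\fod(m+Bn)\,n_\fod\big),\qquad0\le\kappa\le1 .
\end{equation}
Only finitely many of the parameters $\kappa$ are non-zero, and the numbers $\kappa\,l_\fod(m+Bn)$ are integers. Dropping integrality gives \emph{real} broken lines. If $m$ and the parameters are rational, then a multiple of a real broken line is an ordinary one.

For generic $Q$, let $F_{m,Q}\in\NN[[Z]]$ be the generating series, by final class, of the broken lines for $m$ ending at $Q$, with $F_{0,Q}=1$. We use the following from \cite{GHKK} (Theorems 3.5 and 7.5, Propositions 3.8, 6.4 and 7.1).
\begin{enumerate}
\item[(F1)] As $Q$ moves, $F_{m,Q}$ changes by wall-crossing. We write $F_{m,\pm}$ for $Q$ in the positive or negative orthant. If $m\ge0$ then $F_{m,+}=1$.
\item[(F2)] $F_{m_1,Q}F_{m_2,Q}=\sum_n\alpha_nZ^nF_{m_1+m_2+Bn,Q}$, where the $\alpha_n\ge0$ are independent of $Q$, and $\alpha_0=1$.
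\item[(F3)] The set $\Theta(B)$ of $m$ for which $F_{m,+}$ is a polynomial is a saturated monoid containing all $g$-vectors. If $m_1,m_2\in\Theta(B)$, the sum in (F2) is finite.
\end{enumerate}
For $B=\epsilon_J^T$ and $u\in\ZZ^I$ with $u_J\in\Theta(B)$, the Laurent polynomial $\vartheta_u=x^uF_{u_J,+}(y)$ is regular on $\cA_t$. These functions span the image of $\nu$, and up to scalars they are independent of the seed. We also use:

\begin{theorem}[\cite{CMMM}, Theorem 3.10]\label{cmmm}
The polynomial theta functions on $\cA_t$ are linearly independent. The Newton polytope of a finite linear combination of them contains the Newton polytope of each one that occurs.
\end{theorem}

For $g\in\RR^J$ define
\[
h(m,Q;g)=\inf\{(n,g)\mid Z^n\text{ occurs in }F_{m,Q}\}\in[-\infty,0].
\]
By (F2), $h$ is superadditive in $m$. Rescaling broken lines then gives $h(km,Q;g)=kh(m,Q;g)$, so $h$ extends to rational $m$. By (F1),
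\begin{equation}\label{free}
h(m,Q;g)\text{ is unchanged when }Q\text{ crosses only walls with }(n_\fod,g)\ge0 .
\end{equation}
Uniqueness of scattering diagrams shows that $F_{m,Q}$ for $-B$ equals $F_{-m,-Q}$ for $B$. \emph{Unless we say otherwise, $F$ and $h$ refer to $B=\epsilon_J$.}

\subsection{A reciprocity inequality}

\begin{lemma}\label{recip}
For $m,g\in\QQ^J$ we have $h(-g,-;m)\ge h(m,+;g)$.
\end{lemma}

\begin{proof}
We may assume $g\ne0$. Suppose $h(-g,-;m)<c$. Then $h(-g,-;m')<c$ for some generic $m'$ with $m'-m>0$. A straight path from the negative orthant to $m'$ crosses only walls with $(n_\fod,m')>0$. By \eqref{free} there is a broken line $\gamma$ for $-g$, with rational parameters and endpoint $m'$, whose class satisfies $(n,m')<c$. If it has bends $n_i$ at times $-\tau_i$, then
\[
\gamma(-\tau)=m'-\tau g+\sum_i\min(\tau,\tau_i)\,\epsilon n_i .
\]
Define
\[
\gamma^*(-\tau)=\tau\gamma(-1/\tau)=-g+\tau m'+\sum_i\min(\tau,1/\tau_i)\,\epsilon(\tau_in_i).
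\]
Since walls are cones, $\gamma^*$ crosses the same walls in the opposite order. At the $i$th bend, both the bend and the normal speed are multiplied by $\tau_i$. So $\gamma^*$ is a real broken line for $m'$, with the same parameters, with endpoint $-g$, and with class $n^*=\sum\tau_in_i$. Summing the equations $(n_i,\gamma(-\tau_i))=0$ and using skew-symmetry gives $(n^*,g)=(n,m')<c$.

The bends of $\gamma^*$ are transversal and lie in the interiors of walls. Keeping the parameters fixed, we may therefore replace $m'$ by a nearby rational $m''$ with $m''-m>0$, and the endpoint by a nearby generic $Q$ with $Q+g>0$. Thus $h(m'',Q;g)<c$. A straight path from $Q$ to the positive orthant crosses only walls with $(n_\fod,Q)<0$, and these have $(n_\fod,g)>0$. Hence
\[
c>h(m'',+;g)\ge h(m,+;g)+h(m''-m,+;g)=h(m,+;g).\qedhere
\]
\end{proof}

\subsection{Moving a valuation to the positive chamber}
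Fix generic vectors $\rho\in\RR^I$ and $\xi\in\RR^J$. Then $L(\epsilon\rho)=K\cap\QQ^J$. Modulo any power of the maximal ideal, $F_{m,\epsilon\rho+\delta\xi}$ is independent of the small general number $\delta>0$. We denote the limit by $F_{m,\rho}$, and define $h(m,\rho;g)$ accordingly. Property (F2) passes to the limit.

\begin{proposition}\label{transport}
Suppose that zero is the only non-negative balanced grading. Let $u\in\ZZ^I$ satisfy $h(\epsilon v,\rho;\bar u)>-\infty$ for all $v\in\ZZ^I$. Then there is $u'\in\ZZ^I$ such that $h(m,+;\bar u')>-\infty$ for all $m\in\ZZ^J$, and
\[
v\cdot u'+h(\epsilon v,+;\bar u')=v\cdot u+h(\epsilon v,\rho;\bar u)\qquad\text{for all }v\in\ZZ^I .
\]
\end{proposition}

\begin{proof}
\emph{Step I. $h(m,\rho;\bar u)$ is finite for all $m$.}
A vector $\beta\in K$ also grades the cluster algebra with exchange matrix $\epsilon_J^T$, by giving a cluster variable with $g$-vector $m$ the degree $(\beta,m)$. Comparing exchange relations, the $j$th variable of any seed of that algebra has $d_j$ times the degree of the corresponding variable for $\epsilon$. So by hypothesis no non-zero $\beta\in K$ is non-negative on $\Theta(\epsilon_J)$. In other words, $\Theta(\epsilon_J)$ positively spans $\RR^J/K^\perp$.

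Let $m_1\in\Theta(\epsilon_J)$. After scaling $m_1$, there is $m_2\in\Theta(\epsilon_J)$ with $m_1+m_2\in K^\perp$. The sum in (F2) is finite, and its indices lie in $K^\perp$, where $h$ is finite by assumption. Every term of $F_{m_1,\rho}$ occurs in the product, so $h(m_1,\rho;\bar u)$ is finite. Any $m$ has a positive multiple in $\Theta(\epsilon_J)+K^\perp$, and superadditivity gives the claim.

\emph{Step II. Varying a minimal broken line.}
Fix $m_1\in\ZZ^J_{>0}$. By Step I some term $Z^n$ of $F_{m_1,\rho}$ minimizes the integer $n\cdot u$. It comes from a broken line $\gamma$ which starts in the positive orthant, ends at $\epsilon\rho+\delta\xi$, and has the same bends for all small $\delta$. We claim that the parameter at any one wall crossed by $\gamma$ can be varied slightly, by an amount independent of $\delta$.

Trace $\gamma$ backwards from its endpoint. It exists as long as finitely many inequalities $(\beta,q)>0$ hold, where $\beta$ is rational and $q$ is a crossing point with one of the walls concerned. Those which are strict at $\delta=0$ survive a small variation. To treat the others, set $\delta=0$ and $K_1=K\cap m_1^\perp\cap\QQ^J$. The line $\ell$ of the last segment has $L(\ell)=K_1$. Going backwards, the crossing point with $\fod$ has $L=K_1+\QQ n_\fod$, and the preceding line again has $L=K_1$. So in each remaining inequality we may take $\beta\in K_1$. As $K_1$ is orthogonal to every velocity, we have $(\beta,q)=\delta(\beta,\xi)$ whatever the parameters. This proves the claim.

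\emph{Step III. Transport along $\gamma$.}
At a point of $\gamma$, let $\lambda(m,n)$ be the linear form obtained by pulling back $n\cdot u$ through the maps \eqref{bend} of all later bends. Call a crossed wall \emph{negative} if $\lambda(0,n_\fod)<0$ there. By Step II and minimality, $\kappa=1$ at negative walls, and $\kappa=0$ wherever $\lambda(0,n_\fod)>0$. In particular there are finitely many negative crossings. Going backwards, $\lambda$ changes only at these, and it changes by $\lambda(0,n_\fod)\,l_\fod(m+\epsilon n)$. So in the positive orthant
\[
\lambda(m,n)=n\cdot u+s\cdot(m+\epsilon n)\qquad\text{for some }s\in\ZZ^J.
\]

For any $m$, the infimum of $\lambda$ over the terms of $F_{m,\gamma(\tau)}$ is independent of $\tau$. Between negative crossings this is \eqref{free}. At a negative crossing, the part of the series on which $l_\fod(m+\epsilon n)=l$ is multiplied by $(1+Z^{n_\fod})^l$. The coefficients are non-negative on both sides of the wall. So, for either sign of $l$, the infimum of the later form changes by $l\lambda(0,n_\fod)$, which is exactly the difference between the two forms. Negative walls crossed simultaneously are treated together in the same way.

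It remains to put $u'=u+\sum_js_jv_j$. We have shown that $h(m,\rho;\bar u)=s\cdot m+h(m,+;\bar u')$, and $s\cdot\epsilon v=v\cdot(u'-u)$.
\end{proof}

\section{Discs}\label{discsec}

We now replace broken lines by curves. Let $\KK\supset\Bbbk$ be a complete algebraically closed valued field with value group $\RR$, the valuation being trivial on $\Bbbk$. Roots will always be roots in $\KK^*$.

\begin{definition}
An \emph{admissible curve} for $t'\in(\KK^*)^J$ is a collection of non-zero $x_i(z)\in\KK[z^{\pm1}]$ such that:
\begin{enumerate}
\item the frozen $x_i$ have no roots, and no two of the $x_i$ have a common root;
\item with $y_j=t'_jx^{v_j}$, the function $(1+y_j)/x_j$ is regular at the roots of $x_j$.
\end{enumerate}
\end{definition}

Fix $a\in(\KK^*)^I$ with $\val a=\rho$. Given $v\in\ZZ^I$ and $n\in\NN^J$, we look for curves of the form
\begin{equation}\label{curve}
x_i(z)=a_iz^{v(i)}\prod_{\alpha}(z-\zeta_\alpha).
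\end{equation}
Here $v(i)$ is the $i$th coordinate of $v$, and the product is over $n_i$ roots, said to have \emph{colour} $i$. The following is proved in Appendix \ref{app}.

\begin{theorem}\label{exist}
Suppose that $Q=\epsilon\rho+\val t'$ is generic and that $Z^n$ occurs in $F_{\epsilon v,Q}$. Then there is an admissible curve \eqref{curve} for $t'$ with all $\val\zeta_\alpha>0$.
\end{theorem}

\begin{definition}
A \emph{tropical disc} of type $(v,n)$ based at $Q$ is a metric tree $T$ with finitely many edges and a base point, together with the following data. One unbounded path from the base point is the \emph{spine}. Each other unbounded edge is a \emph{leg}, and has a colour $j\in J$ and a class $ke_j$ with $k>0$. These classes sum to $n$. The class $\beta$ of any edge is the sum of the classes of the legs beyond it. A map $w:T\to\RR^I$ has slope $v+\beta$ on the spine and slope $\beta$ elsewhere, measured away from the base point. Put $Q(p)=Q+\epsilon(w(p)-w(\text{base}))$. Then $Q_j$ is constant on a leg of colour $j$, and we require this constant to be zero.
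\end{definition}

An admissible curve gives a tropical disc. Take for $T$ the convex hull, in the Berkovich line, of the Gauss point, the origin, and the roots in the open unit disc. Put $w(p)=\val_px$, so that $Q(p)=\val_py$.

By skew-symmetry and induction from the legs, $(\beta,Q(p))=0$ along each edge of class $\beta$ off the spine. Suppose now that $L_0=L(Q)$ is contained in $K$. Call an edge off the spine \emph{contracted} if its class lies in $L_0$. Then $Q(p)$ is constant along it. Legs are not contracted, because $v_j\ne0$. A non-contracted edge off the spine is \emph{turning} if it is the first one on its path from the spine, or if its class is not proportional modulo $L_0$ to that of the previous one.

\begin{lemma}\label{rigid}
Fix $v$, $n$, $w(\text{base})$, and $Q$ with $L_0\subset K$.
\begin{enumerate}
\item The line containing the image under $Q(\cdot)$ of an edge of the spine has $L=L_0$. For a non-contracted edge of class $\beta$ off the spine, the line $Q(p)+\RR\epsilon\beta$ has $L=L_0+\QQ\beta$.
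\item The distances from the base point to the vertices on the spine lie in a finite set of positive numbers. Modulo $L_0\otimes\RR$, the values of $w$ at the starting points of turning edges lie in a finite set.
\item There is $\eta>0$ with the following property. Suppose $Q$ and the constants on the legs are moved by at most $\eta$. Then the vertices on the spine lie at distance between $\eta$ and $1/\eta$ from the base point. If $L_0=0$, then moreover the paths to two legs of different colours separate within distance $1/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We argue outwards from the base point, allowing a line to degenerate to a point. At a vertex $q$ on the spine, $L(Q(q))/L_0$ has dimension at most one and contains the classes branching off. So the change of direction at $q$ is orthogonal to $L(Q(q))$, and the next line of the spine again has $L=L_0$.

Now let a non-contracted edge of class $\beta'$ start at $q$. Then $Q(q)$ lies on the line of the previous non-contracted edge, or on a line of the spine. So $L(Q(q))/L_0$ is either a line, or a plane on which $(\cdot,\epsilon\,\cdot)$ is non-degenerate. In both cases the orthogonal of $\beta'$ in it is spanned by $\beta'$.

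(2) At a vertex $q$ on the spine, let $\beta$ be the class of a first non-contracted edge. By (1), the equation $(\beta,Q(q))=0$ determines $q$ on its line, and it fails at the base point. From the start of a turning edge of class $\beta$ to the start of the next, of class $\beta'$, the map $w$ changes by some multiple $\lambda\beta$ modulo $L_0\otimes\RR$. By (1), the equation $(\beta',Q(q))=0$ determines $\lambda$. There are only finitely many possible sequences of classes.

(3) First suppose nothing is moved. The claim on the spine is (2). Where the paths to legs of different colours separate, one of them has a turning edge still to come. If $L_0=0$, then $w$ is bounded at the start of that edge. This bounds the distance, because slopes off the spine lie in $\NN^J\setminus\{0\}$.

In general, for each of the finitely many combinatorial types, the conditions on the legs are linear equations in the non-negative edge lengths. If the unperturbed system has no solution, neither does a slightly perturbed one. Otherwise each perturbed solution is uniformly close to an unperturbed one, by Hoffman's bound \cite{H}.
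\end{proof}

Given an admissible curve, the exchange relations define a curve in every other seed. We can now pass to the fibre $\cA_t$.

\begin{proposition}\label{limit}
Suppose $Z^n$ occurs in $F_{\epsilon v,\rho}$, and let $\cS$ be a finite connected set of seeds containing the initial one. Then there are a sequence $t^{(r)}\to t$ and curves \eqref{curve} for $t^{(r)}$, admissible in every seed of $\cS$, whose roots converge in the punctured open unit disc.
\end{proposition}

\begin{proof}
We first check that the curves of Theorem \ref{exist} stay admissible under mutation. On a general large circle $\val y$ is generic, and this persists in each seed. Use that circle as the base point. By Lemma \ref{rigid}(1), $Q_k$ does not vanish identically on a leg of colour $j\ne k$. So $1+y_k$ does not vanish at the roots of $x_j$. Up to a constant, the mutated variable is
\[
x_k'=x_k^{-1}(1+y_k)\prod_ix_i^{[-\epsilon_{ki}]_+}.
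\]
It is therefore a Laurent polynomial having no root in common with any $x_j$, $j\neq k$. At its roots, $(1+y_k^{-1})/x_k'$ is regular. For $j\ne k$ we have $y_j'=y_j(1+y_k^{-\operatorname{sgn}\epsilon_{jk}})^{-\epsilon_{jk}}$, which is congruent to $y_j$ modulo $x_j$. So the mutated curve is admissible.

The pairs $(t',\zeta)$ giving curves admissible in all seeds of $\cS$ form a constructible set $\cZ$. Let $\overline\cZ$ be its Zariski closure in $\GG_m^J\times(\mathbb P^1)^{|n|}$. Then $\cZ$ is also dense in $\overline\cZ$ for the valuation topology. Apply Lemma \ref{rigid}(3) at $Q=\epsilon\rho$, and let $\Omega$ be the irreducible affinoid where all $|\val t_j'|\le\eta$. Over $\Omega$, the function $\min_\alpha\val\zeta_\alpha$ takes no value in $(0,\eta)$ on $\cZ$, hence none on $\overline\cZ$. So the locus where it is at least $\eta$ is open and closed, and is therefore proper over $\Omega$.

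The image of this locus is a closed analytic subset of $\Omega$. By Theorem \ref{exist} it contains all $t'$ with $\val t'=\delta\xi$, so it is the whole of $\Omega$. Choose a point of the locus over $t$, and approximate it by points of $\cZ$. Their roots stay away from the origin by Lemma \ref{rigid}(3).
\end{proof}

\section{Convexity of regular functions}\label{convsec}

This section proves that the functions of Theorem \ref{main} remain regular on the limits of the curves just constructed. For a Laurent polynomial $f$, write $\phi_f(v)=\min\{v\cdot u\mid u\in\Newt(f)\}$.

\begin{theorem}\label{convex}
Let $0\ne f\in\up(\cA_t)$ be homogeneous, and let $u$ be the exponent of $f$ minimizing $\rho\cdot u$. Assume one of the following:
\begin{enumerate}
\item[(a)] The degree of $f$ is a non-negative real combination of the degrees of the $x_j$.
\item[(b)] $\cA_t$ is totally coprime, and zero is the only non-negative balanced grading.
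\end{enumerate}
Then $v\cdot u+h(\epsilon v,\rho;\bar u)\ge\phi_f(v)$ for all $v\in\ZZ^I$.
\end{theorem}

In case (a) we take for $\cS$ the initial seed alone. In case (b), compactness of the unit sphere of $K$ gives a finite connected $\cS$ such that no non-zero $\beta\in K$ is non-negative on all its cluster variables. Fix a term $Z^n$ of $F_{\epsilon v,\rho}$, and a sequence of curves as in Proposition \ref{limit}.

We may assume $\val t^{(r)}=0$. In each seed of $\cS$, the value of $w$ at the Gauss point is obtained from $\rho$ by a unimodular transformation. So Lemma \ref{rigid} applies there, with $L_0=K\cap\QQ^J$. Below, ``bounded'' means bounded independently of $r$, and we pass to subsequences freely. All slopes are bounded.

\begin{lemma}\label{noescape}
Assume (b). Let $p_r$ be a point on a non-contracted edge, off the spine, of the $r$th disc. If $w(p_r)$ is bounded modulo $K$, then it is bounded.
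\end{lemma}

\begin{proof}
Otherwise $w(p_r)=\beta_r+O(1)$, with $\beta_r\in K$ and $|\beta_r|\to\infty$. The distance from $p_r$ to the spine then tends to infinity. We show that each seed of $\cS$ has the following property.
\begin{enumerate}
\item[$(*)$] $w(p_r)$ differs by $O(1)$ from the vector of $\beta_r$-degrees of the cluster variables, and $p_r$ is at bounded distance from a non-contracted edge off the spine.
\end{enumerate}
In each seed $w(p_r)$ is bounded below, since slopes off the spine are non-negative. So $(*)$ makes a limit of $\beta_r/|\beta_r|$ non-negative on all of $\cS$, a contradiction.

We use an elementary estimate. Suppose a rational function $\mu$ has constant valuation on the ball of radius $R$ about a point $p$ of the Berkovich line. Then its zeros and poles can be paired within discs at distance $R$ from $p$. Hence there is a constant $c$ with
\begin{equation}\label{const}
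\val_q(\mu/c-1)\ge R-\operatorname{dist}(p,q)\qquad\text{for $q$ in the ball.}
\end{equation}

\emph{Step I. If a seed satisfies $(*)$, then $\val_{p_r}(1+y_k)$ is bounded for each $k$.}
Suppose it tends to infinity. Then $Q_k=0$ on a segment of the nearby non-contracted edge. By Lemma \ref{rigid}(1), the class of that edge lies in $\RR e_k+K$. Move $p_r$ onto it. Let $T'$ be the largest subtree containing this edge whose edges are off the spine and have classes in $\RR e_k+K$. On $T'$ write $w\equiv w(p_r)+\lambda e_k$ modulo $K$.

Call a point where $T'$ meets another edge an \emph{exit}. If that edge is off the spine, its class $\beta'$ has $(\beta',\epsilon e_k)\ne0$ by Lemma \ref{rigid}(1), so the equation $(\beta',Q)=0$ bounds $\lambda$ at the exit. At an exit on the spine, $w$ itself is bounded. In both cases $Q_k$ is non-constant along the other edge, so $\val(1+y_k)=0$ at the exit. Thus $\lambda$ is bounded at the exits, and their distance from $p_r$ tends to infinity.

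The function $\lambda$ is harmonic on $T'$ away from the exits, and its slopes lie in a finite set. Follow one path from $p_r$ along which $\lambda$ strictly increases, and another along which it strictly decreases. On these paths $|\lambda|$ grows at least linearly, so their distance from the exits tends to infinity. They must therefore end in legs. The colours $j,j'$ of these legs are distinct, since $v_j$ is a positive and $v_{j'}$ a negative multiple of $v_k$.

Let $\mu$ be the primitive monomial in the direction $v_k$. Its valuation is constant on $T'$. By \eqref{const}, applied along the two paths, the values of $\mu$ at the ends of the two legs have ratio tending to $1$. The first value is a root of $1+y_j$ and the second a root of $1+y_{j'}$, both viewed as Laurent polynomials in $\mu$. In the limit these binomials have a common root. This contradicts coprimality.

\emph{Step II. Property $(*)$ is preserved by mutation at $k$.}
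The statement about $w(p_r)$ follows from Step I and the exchange relation. Suppose the second statement fails in the new seed. Then the new map $w$ is constant modulo $K$ on balls about $p_r$ of radius tending to infinity. In particular $\val y_k$ is constant on them. By \eqref{const} and Step I, $\val(1+y_k)$ is constant on any ball of fixed radius about $p_r$, once $r$ is large. Then the old map $w$ is also constant modulo $K$ on that ball, contrary to $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $x(z)$ be the limit of our curves. It suffices to show that $f(x(z))$ is a Laurent polynomial in $z$. Indeed, its order at the origin is at least $\phi_f(v)$. At the Gauss point the term $x^u$ of $f$ dominates all the others, so $z^{(v+n)\cdot u}$ occurs in $f(x(z))$. This gives $(v+n)\cdot u\ge\phi_f(v)$, as required.

A pole can only occur at a limit $z_0$ of roots. Let $D$ be a closed disc about $z_0$ containing neither the origin nor any other such limit. For large $r$ the boundary point of $D$ lies on an edge whose class $\beta$ counts the roots tending to $z_0$. Put
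\[
S=\{j\in J\mid e_j\in\RR\beta+K\}.
\]
Then $\epsilon_{jk}=0$ for $j,k\in S$. Expand $f$ in the variables $x_j$, $j\in S$, and consider the coefficient of $\prod_Sx_j^{k_j}$. Mutating at all $j\in S$ with $k_j<0$ shows that it is divisible by $\prod_S(1+y_j)^{[-k_j]_+}$. So $f$ is a polynomial in $x_j$ and $(1+y_j)/x_j$ for $j\in S$, and in $x_i^{\pm1}$ for $i\notin S$. Replacing $t$ by $t^{(r)}$ in this expression gives Laurent polynomials $f_r\to f$, with bounded support and the same degree as $f$.

On each path descending from the boundary of $D$, take the first edge whose class is not in $\RR\beta+K$, if there is one. Remove the open disc which this edge enters. What remains of $D$ is an affinoid $D_r$. Its roots all have colours in $S$, so $f_r$, restricted to the $r$th curve, is regular on $D_r$.

The Shilov boundary of $D_r$ consists of the boundary point of $D$ and the starting points $p$ of the chosen edges. At the former, $w$ is bounded. At the latter, $w(p)$ is bounded below, and it is bounded modulo $K$. This last fact is clear if $\beta\in K$, and otherwise follows from Lemma \ref{rigid}(2), since the chosen edges are turning.

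We claim that $w(p)\cdot u_1$ is bounded below for each exponent $u_1$ of $f_r$. In case (a), $u_1$ is the sum of a non-negative vector and a vector annihilating $K$, which gives the claim. In case (b) it follows from Lemma \ref{noescape}. By the maximum principle, $|f_r|$ is then bounded on $D_r$, uniformly in $r$. Each point of $D\setminus\{z_0\}$ lies in $D_r$ for large $r$. So $f(x(z))$ is bounded near $z_0$, and has no pole there.
\end{proof}

\section{The middle and upper cluster algebras}\label{proofsec}

Lemma \ref{recip} leads to theta functions of the Langlands dual data. To return to the original data, we run the argument a second time.

\begin{lemma}\label{poly}
Let $u\in\ZZ^I$, and suppose $h(m,+;\bar u)>-\infty$ for all $m$. Then $\vartheta_u$ is a polynomial theta function, and each of its terms $x^uy^n$ satisfies $n\cdot m\ge h(m,+;\bar u)$ for all $m\in\QQ^J$.
\end{lemma}

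\begin{proof}
Choose $k>0$ with $k\bar u$ integral, and let $G$ be the series $F_{k\bar u,+}$ for $B=-\epsilon_J$. By Lemma \ref{recip}, its terms $Z^n$ satisfy
\begin{equation}\label{Gbound}
(n,m)\ge k\,h(m,+;\bar u)\qquad\text{for all }m.
\end{equation}
So $G$ is a polynomial. Thus $x^{k\bar u}G(y)$ is a theta function, and hence a regular function, for the exchange matrix $(-\epsilon_J^T\mid\mathrm{Id})$ with weights $1/d_j$.

This matrix has $K=0$. Apply Theorem \ref{convex}(a) to it, with $\rho$ mapping into the positive orthant, and then apply Lemma \ref{recip} to it. We find that the terms $Z^{n'}$ of the series $F_{ku_J,+}$ for $B=\epsilon_J^T$ satisfy
\[
\sum_jn_j'm_j'/d_j\ \ge\ \min\{n\cdot m'\mid Z^n\text{ occurs in }G\}\qquad\text{for all }m'\in\QQ^J.
\]
Put $m_j'=d_jm_j$ and use \eqref{Gbound}. Since $Z^{kn}$ occurs in $F_{ku_J,+}$ whenever $Z^n$ occurs in $F_{u_J,+}$, we get the stated inequality. It leaves only finitely many $n$.
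\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Injectivity is Theorem \ref{cmmm}. For surjectivity, fix a degree. In case (1) we choose the initial seed so that (a) of Theorem \ref{convex} holds in this degree. In case (2), condition (b) holds.

Fix a polytope $P$. Let $E$ be the space of $f\in\up(\cA_t)$ of the given degree with $\Newt(f)\subset P$. Its dimension is the number of vectors $u$ which occur as the $\rho$-minimal exponent of some $f\in E$. For such $u$ and $f$, Theorem \ref{convex} and Proposition \ref{transport} give $u'\in\ZZ^I$ with
\begin{equation}\label{squeeze}
\phi_f(v)\ \le\ v\cdot u'+h(\epsilon v,+;\bar u')\ \le\ v\cdot u\qquad\text{for all }v\in\ZZ^I.
\end{equation}
By Lemma \ref{poly}, $\vartheta_{u'}$ is a polynomial theta function. The same lemma and the first inequality show that its exponents lie in $\Newt(f)$. So $\vartheta_{u'}\in E$.

On an open cone containing $\rho$ we have $\phi_f(v)=v\cdot u$, so by \eqref{squeeze} the vector $u'$ determines $u$. We have therefore found $\dim E$ distinct theta functions in $E$. By Theorem \ref{cmmm} they span it.
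\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If every degree is a cluster degree, then no non-zero balanced grading is non-negative. So (1) follows from Theorem \ref{main}(1). In (2) we have $K\cap\RR^J_{\ge0}=0$, so the degrees of the $x_j$ positively span $K^*$. Thus (2), like (3), is a case of (1).

For (4), note that $\cA_{\prin}$ is an $\cA$ variety with $K=0$. The case of $\cX$ follows by taking torus invariants, as in \cite{GHKK}, Corollary 7.13. Finally, fix a polytope $P$. For $f$ supported in $P$, being Laurent in the adjacent seeds is a system of linear equations with coefficients in $\Bbbk[t^{\pm1}]$. Outside a proper closed subset of $T_M$, every solution is the specialization of a solution over $\Bbbk[t^{\pm1}]$. By \cite{BFZ}, Corollary 1.9, the latter lies in $\up(\cA_{\prin})=\midd(\cA_{\prin})$. Countably many $P$ suffice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
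Here $y_i=t_i(x_{i+1}/x_{i-1})^b$ and $K=\RR(1,\dots,1)$. In every seed all entries of $\epsilon$ are divisible by $b$. So every cluster variable has degree $\pm1$ modulo $b$, and in particular non-zero degree. Two proportional rows would give an element of $K$ with only two non-zero coordinates. Hence $\cA$ is totally coprime.

Let $W_i$ be the $i$th term of $W$. The variable $x_i$ has exponent $-1$ in $W_{i-1}$ and $W_i$, and positive exponent in the other terms. Moreover $W_{i-1}/W_i=x^{v_i}$. So $W$ is Laurent in all adjacent seeds, and $W\in\up(\cA)$ by \cite{BFZ}, Corollary 1.7.

Suppose $W$ is a linear combination of polynomial theta functions. By Theorem \ref{cmmm}, their exponents lie in $\Newt(W)$ and are congruent to $(-1,\dots,-1)$ modulo $b$. The only such points are the vertices. By positivity, specializing to $\cA$ cancels no terms of a theta function. So the same linear combination on $\cA_{\prin}$ has the form $\sum c_i(t)W_i$, with $c_i(1)=1$. It is Laurent after mutation at $i$ only if $c_{i-1}=t_ic_i$. Going round the cycle gives $(t_1\cdots t_N-1)c_1=0$, a contradiction.
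\end{proof}

\appendix
\section{Construction of discs}\label{app}

We prove Theorem \ref{exist}. The plan is to solve the equations $y_j(\zeta_\alpha)=-1$ one root at a time, and to use the symmetric group to discard the spurious solutions in which roots collide. Put $m=\epsilon v$.

We first recall the tropical formula for theta functions, \cite{M1}, \S3, which rests on the perturbation method of \cite{GPS}. Let $\cB$ be a multiset of classes $\beta_\alpha=k_\alpha e_{j_\alpha}$ with sum $n$. Consider trivalent tropical discs based at $Q$, with legs labelled by $\cB$, where the constants on the legs are small general numbers instead of zero. At a vertex $p$ with outgoing classes $\beta',\beta''$, put $\mu_p=|(\beta',\epsilon\beta'')|$. If the branch $\beta''$ contains the spine, put instead $\mu_p=|(\beta',m+\epsilon\beta'')|$. Let $N(\cB)$ be the sum, over these discs, of $\prod_p\mu_p\big/\prod_\alpha d_{j_\alpha}k_\alpha$. Then the coefficient of $Z^n$ in $F_{m,Q}$ is
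\begin{equation}\label{tropformula}
\sum_\cB\frac{N(\cB)}{|\Aut\cB|}\prod_\alpha\frac{(-1)^{k_\alpha-1}}{k_\alpha}.
\end{equation}

\emph{Step I. A finite map.}
Let $U$ be the analytic space of tuples $\zeta$ in the punctured open unit disc, with roots of different colours distinct. Since $\epsilon_{jj}=0$, there is a map
\[
\mathrm{ev}:U\to\GG_m^{|n|},\qquad\mathrm{ev}(\zeta)_\alpha=y_j(\zeta_\alpha),\quad j\text{ the colour of }\alpha.
\]
It is equivariant for the group $G=\prod_jS_{n_j}$. Take $\eta$ from Lemma \ref{rigid}(3), and let $C\subset\GG_m^{|n|}$ be the affinoid where all $|\val c_\alpha|\le\eta$. By that lemma, $\mathrm{ev}^{-1}(C)$ is an affinoid domain in $U$. As $U$ has no boundary, the map $\mathrm{ev}^{-1}(C)\to C$ is proper, hence finite. Both sides are regular of the same dimension, so it is flat.

Let $R_c$ be the ring of the fibre over $c$. For $\sigma\in G$, the trace of $\sigma$ on $R_c$ is constant as $c$ varies in the connected space $C^\sigma$. We compute it at a point $c$ with general valuations. Let $\cB$ be the cycle type of $\sigma$.

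\emph{Step II. The fibre of $U^\sigma$ over $c$ consists of $N(\cB)$ reduced points.}
The tree of a point of this fibre has at most $|\cB|$ bounded edges. The $|\cB|$ general constants on its legs are affine functions of the edge lengths, so the tree is trivalent.

Conversely, fix a trivalent disc. In each branch choose a representative root, compatibly with inclusions of branches, and taking the origin for a branch containing the spine. Let $\delta_p$ be the difference of the representatives of the two branches at $p$. The $\delta_p$ are linear coordinates on $U^\sigma$, and their valuations are prescribed by the disc. To leading order, the difference of two roots separating at $p$ is $\pm\delta_p$. So to leading order $\mathrm{ev}$ is a monomial map, with some exponent matrix $A$. By Hensel's lemma the disc has $|\det A|$ lifts, all reduced.

Multiply row $\alpha$ of $A$ by $d_{j_\alpha}k_\alpha$. The entry in column $p$ is then zero unless the leg $\alpha$ lies beyond $p$. In that case it is $(\beta_\alpha,\epsilon\beta'')$, where $\beta''$ is the class of the other branch at $p$, with $m$ added to $\epsilon\beta''$ if that branch contains the spine.

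If two legs meet at $p$, then column $p$ has just the two entries $\pm\mu_p$. Adding one of these rows to the other and expanding leaves the matrix of the tree in which the two legs are merged. If a leg $\alpha$ meets the last edge of the spine at $p$, the column has the single entry $\pm\mu_p$. Expanding removes the leg and replaces $m$ by $m+\epsilon\beta_\alpha$. By induction, $|\det A|=\prod\mu_p/\prod d_{j_\alpha}k_\alpha$.

\emph{Step III. The trace of $\sigma$ is $N(\cB)$.}
Only fixed points contribute to the trace. Let $\mathcal O$ be the local ring of $U$ at such a point. Let $R$ and $\mathcal O'$ be its quotients defining the fibre and $U^\sigma$. Let $\Lambda$ be the sum of the non-trivial eigenspaces of $\sigma$ in the permutation representation.

We compute the alternating trace of $\sigma$ on $\operatorname{Tor}^{\mathcal O}_*(R,\mathcal O')$ in two ways. The Koszul resolution of $\mathcal O'$ gives $\tr(\sigma|R)\det(1-\sigma|\Lambda)$. The Koszul resolution of $R$ gives $\det(1-\sigma|\Lambda)$. Indeed, on $U^\sigma$ the non-invariant components of $\mathrm{ev}-c$ vanish, and by Step II the invariant ones are local coordinates. So $\tr(\sigma|R)=1$.

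\emph{Step IV. The sign representation.}
The proportion of $\sigma\in G$ with cycle type $\cB$ is $1/(|\Aut\cB|\prod k_\alpha)$. So \eqref{tropformula} is the multiplicity of the sign representation in $R_c$ for $c=(-1,\dots,-1)$. By hypothesis it is non-zero. Hence at some point $\zeta$ of this fibre, the local ring $R$ contains the sign representation of the stabilizer of $\zeta$.

We claim that $\zeta$ gives an admissible curve. Suppose that $x_j$ has a root $z_0$ of multiplicity $k$, at which $1+y_j$ vanishes to order $l<k$. The function $y_j(z)$ does not involve the roots of colour $j$. By Weierstrass preparation, the $k$ coordinates $\zeta_\alpha$ centred at $z_0$ therefore satisfy in $R$ a monic polynomial of degree $l$ with $S_k$-invariant coefficients. So $R$ is spanned, over its $S_k$-invariants, by monomials in these coordinates with all exponents less than $l$. Each such monomial has two equal exponents, and is killed by antisymmetrization. This contradicts the choice of $\zeta$. \qed

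\begin{thebibliography}{CMMM}
\bibitem[BFZ]{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem[CMMM]{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.
\bibitem[F]{F} J.~Fei, \emph{Theta functions and intrinsic mirrors of Laurent phenomenon algebras}, arXiv:2611.32571.
\bibitem[FG]{FG} V.~Fock and A.~Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem[GPS]{GPS} M.~Gross, R.~Pandharipande and B.~Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).
\bibitem[H]{H} A.~J.~Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Res. Nat. Bur. Standards 49 (1952).
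\bibitem[KY]{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).
\bibitem[M1]{M1} T.~Mandel, \emph{Scattering diagrams, theta functions, and refined tropical curve counts}, J. London Math. Soc. 104 (2021).
\bibitem[M2]{M2} T.~Mandel, \emph{Theta bases and log Gromov--Witten invariants of cluster varieties}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem[Mu]{Mu} G.~Muller, \emph{The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. 23 (2016).
\bibitem[Q]{Q} F.~Qin, \emph{Bases for upper cluster algebras and tropical points}, arXiv:1902.09507.
\bibitem[Z]{Z} Y.~Zhou, \emph{Cluster structures and subfans in scattering diagrams}, SIGMA 16 (2020), 013.
\end{thebibliography}
\end{document}
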